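# Monoidal categorification of iquantum groups and quantum character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply-laced semisimple Lie algebra, and every ribbon graph with edges labelled by diagram automorphisms, we construct a monoidal abelian category which categorifies a graded form of the associated quantum moduli algebra. Its simple objects give a dual canonical basis. Subquotients categorify the Drinfeld doubles and all quasi-split universal iquantum groups of simply-laced finite type, together with their dual canonical bases. It also follows that, in types A, D and E, the skein algebra of any oriented surface with boundary has a basis with positive structure constants.

## 1. Introduction

Let $\widehat{\mathbf U}$ be the Drinfeld double of a quantum Borel subalgebra, with Cartan generators not inverted, and let $\widehat{\mathbf U}^\imath$ be a quasi-split universal iquantum group. Qin [Qin] found a positive basis of $\widehat{\mathbf U}$ in type ADE using cyclic quiver varieties, and Berenstein–Greenstein [BG] defined a basis algebraically. Lu–Wang [LW] and Lu–Pan [LP] treated $\widehat{\mathbf U}^\imath$ of type ADE other than $\mathrm{AIII}_{2r}$. Chen, Lu, Pan, Ruan and Wang [CLPRW] then constructed the dual canonical basis of $\widehat{\mathbf U}^\imath$ in every finite type. They stated two positivity conjectures and asked for a precise connection with monoidal categorification.

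Their iHopf product is obtained by contracting the left leg of one factor with the right leg of another. The same operation, repeated at the vertices of a graph, produces the moduli algebras which quantize character varieties [FR, AGS, BBJ]. The invariants of these algebras are the skein algebras of surfaces.

Positive bases are a central problem in that setting too. For $\mathfrak{sl}_2$, Thurston's band basis [Th] was proved positive by Queffelec [Que]. For $SL_n$ with $n>3$, the existence of good bases is listed as an open problem in [CHW], and Huang–Wang [HW] categorify the reduced stated skein algebras of polygons. Theta bases [GS, DM] are positive, but they are bases of cluster algebras. For a graph with one edge and two vertices, positivity is Lusztig's conjecture on the coproduct of $\dot{\mathbf U}$, proved by Fang–He [FH].

We aim to categorify all these algebras at once, uniformly in types A, D and E. To a *decorated graph* $\Gamma$ (§2.2) we attach a filtered algebra $\mathbf A_\Gamma$, with a standard basis $\{\mathbf s^*\}$ and a dual canonical basis $\{C_{\mathbf s}\}$. Its Rees algebra $\widehat{\mathbf A}_\Gamma$ has $\mathbf A_\Gamma$ as a central reduction, just as $\widehat{\mathbf U}$ has the quantum group.

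**Theorem A** (Theorem 5.1). *Let $\mathfrak g$ be simply-laced and let $\Gamma$ be any decorated graph. There is a monoidal abelian category $\mathcal C_\Gamma$ of finite length, with exact product, whose Grothendieck ring twisted by a bicharacter is $\widehat{\mathbf A}_\Gamma$. Its simple objects, up to shift, are the dual canonical basis elements.*

**Theorem B** (Corollary 5.2). *The basis $\{C_{\mathbf s}\}$ has positive structure constants, and $\mathbf s^*\in C_{\mathbf s}+\sum v\mathbb N[v]\,C_{\mathbf s'}$. In particular, for every simply-laced $\mathfrak g$, the skein algebra of a compact connected oriented surface with nonempty boundary has a positive basis.*

The graph with one loop leads back to the starting point.

**Theorem C** (Theorem 6.2). *Every quasi-split $\widehat{\mathbf U}^\imath$ of simply-laced finite type, including $\widehat{\mathbf U}$, is categorified by a monoidal subquotient of some $\mathcal C_\Gamma$. The simple objects give the dual canonical basis of [CLPRW], and both positivity conjectures of that paper hold in these types.*

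In the cases covered by [Qin, LW], a category could also be extracted from the quiver varieties used there. Those varieties are not available for a general graph, so we use a different geometry. A vertex of $\Gamma$ becomes a stack of framed representations of a Dynkin quiver. An edge becomes the kernel of an operator from $\dot{\mathbf U}$, and gluing edges at a vertex becomes Hall induction. The key point is that these kernels are Verdier self-dual, which we prove by compactifying the diagonal (Lemma 4.3). A point count then identifies the basis with simple perverse sheaves.

Several ideas are borrowed. Framed quivers realize tensor products in [Zh], and kernels realize $\dot{\mathbf U}$ in [BLM, Li]. The modules of §3 are a form of Radford's construction [Ra]. Compactified diagonals appear in [DW], the numerical criterion for simplicity is Katz's [Katz], and the passage to Ext algebras follows [VV].

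We do not treat closed surfaces, and we do not compare different graphs on the same surface. The simply-laced hypothesis is discussed in Remark 6.3.

Section 2 defines the algebras and their bases. Section 3 realizes them by functions over finite fields, and Section 4 by perverse sheaves. Theorems A and B are proved in Section 5, and Theorem C in Section 6.

## 2. Quantum groups and graph algebras

In this section we fix conventions and construct the bases algebraically.

### 2.1. Quantum groups

Let $\mathfrak g$ be semisimple and simply-laced, with Dynkin diagram $\mathbb I$, weight lattice $X$ and $(\alpha_i,\alpha_i)=2$. Write $\mu_i=(\alpha_i,\mu)$. Fix an even $D$ with $D(X,X)\subset\mathbb Z$, and put $\mathcal A=\mathbb Z[v^{\pm1}]$ and $\mathcal Z=\mathbb Z[v^{\pm1/D}]$.

We use $\mathbf f$, $\mathbf U$, $\dot{\mathbf U}$ and the canonical bases $\mathbf B$, $\dot{\mathbf B}$ of [Lu93], with scalars extended to $\mathbb Q(v^{1/D})$ when needed. Crystal lattices are taken at $v=0$. The coproduct is
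$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .$$
Let $\varphi$ be the anti-involution exchanging $E_i,F_i$ and fixing $K_i$. Put $\Delta'=(\varphi\otimes\varphi)\Delta\varphi$. Let $\Pi$ act by $v^{-(\mu,\nu)}$ on vectors of weight $(\mu,\nu)$. Then
$$\Pi\,\Delta(u)=\Delta'(u)\,\Pi. \tag{2.1}$$

The quasi-R-matrix $\Theta=\sum\Theta^-\otimes\Theta^+=1-(v-v^{-1})\sum_i F_i\otimes E_i+\cdots$ is integral, and $\beta=\Theta\circ\Pi\circ\mathrm{flip}$ is a braiding. Bar involutions $\psi$ on two modules give the bar involution $\Theta(\psi\otimes\psi)$ on their tensor product. This construction is associative, and $\psi\beta\psi=\beta^{-1}$. See [Lu93, Chapters 4, 24, 27, 32].

For dominant $\lambda$, let $\dot{\mathbf U}_\lambda$ be the quotient $\bigoplus_{\mu\le\lambda}\operatorname{End}V(\mu)$ of $\dot{\mathbf U}$. The nonzero images of $\dot{\mathbf B}$ form a basis $\dot{\mathbf B}_\lambda$ of it [Lu93, Chapter 29]. Let $u\otimes u'$ act by $a\mapsto ua\varphi(u')$. Then $\operatorname{End}V(\mu)\cong V(\mu)\otimes V(\mu)$ is generated by the projection $p_\mu$ onto the highest weight line. We need Kashiwara's Peter–Weyl theorem [Ka93, Ka94]:

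**(PW)** $\dot{\mathbf B}_\lambda$ lies in the sum of the lower crystal lattices generated by the $p_\mu$, and reduces at $v=0$ to their crystal basis.

### 2.2. Graph algebras

Let $\mathcal O=\bigcup_\lambda\dot{\mathbf U}_\lambda^*$, with product
$$(f\circ f')(a)=(f\otimes f')(\Pi\,\Delta(a)) \tag{2.2}$$
and bar involution $\bar f(a)=\overline{f(\bar a)}$. For a diagram automorphism $\tau$, define the *tail* and *head* actions of $u\in\mathbf U$ by
$$f\mapsto f(\varphi\tau(u)\,\cdot\,),\qquad f\mapsto f(\,\cdot\,u).$$
They commute, and by (2.1) $\mathcal O$ is a module algebra for each.

Suppose an algebra with a bar involution $\psi$ is a module algebra for several commuting actions. To *fuse* two of them, $\triangleright_1$ and $\triangleright_2$, we replace them by their diagonal action, replace $\psi$ by $\Theta\psi$, and use the product
$$a\cdot a'=\sum v^{-(\mathrm{wt}_2a,\ \mathrm{wt}_1a')}(\Theta^+\triangleright_2a)(\Theta^-\triangleright_1a'). \tag{2.3}$$
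In other words the product $m$ becomes $m\circ\beta_{23}$, where the four actions on $a\otimes a'$ are numbered in order. By the braid relations the result is an associative module algebra, and iterated fusion is independent of bracketing.

A *decorated graph* is a finite oriented graph without isolated vertices, with a linear order on the half-edges at each vertex and a diagram automorphism $\tau_e$ on each edge $e$. We define $\mathbf A_\Gamma$ by taking one copy of $\mathcal O$ for each edge and fusing, in order, the half-edges at each vertex. One copy of $\mathbf U$ then acts for each vertex. We write $\Gamma^\circ$ for the disjoint union of the edges of $\Gamma$.

For dominant weights $\boldsymbol\lambda=(\lambda_e)$, put
$$\mathbf D_{\boldsymbol\lambda}=\bigotimes_e\dot{\mathbf U}_{\lambda_e},\qquad \mathbf A_{\boldsymbol\lambda}=\mathbf D_{\boldsymbol\lambda}^*\subset\mathbf A_\Gamma .$$
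Then $\mathbf A_{\boldsymbol\lambda'}\mathbf A_{\boldsymbol\lambda''}\subset\mathbf A_{\boldsymbol\lambda'+\boldsymbol\lambda''}$. The Rees algebra is $\widehat{\mathbf A}_\Gamma=\bigoplus_{\boldsymbol\lambda}\mathbf A_{\boldsymbol\lambda}$.

**Lemma 2.1.** *We have $\psi(aa')=v^{(\mathrm{wt}\,a,\ \mathrm{wt}\,a')}\psi(a')\psi(a)$, where the exponent is summed over the vertices.*

*Proof.* For $\mathcal O$ this follows from (2.1), since conjugating $\Delta$ by the bar involution gives $(\Delta')^{\mathrm{op}}$. In general the assertion says that $\psi m\psi=m\beta^{-1}$. After a fusion,
$$\psi(m\beta_{23})\psi=m(\beta^{-1}\otimes\beta^{-1})\beta_{23}^{-1}=(m\beta_{23})\beta_{12,34}^{-1},$$
so the property is preserved. ∎

### 2.3. Dual canonical bases

The products $\mathbf s=\bigotimes_e b_e$, with $b_e\in\dot{\mathbf B}_{\lambda_e}$, form a basis of $\mathbf D_{\boldsymbol\lambda}$. The dual basis $\{\mathbf s^*\}$ is the *standard basis*. The map $\psi$ preserves its $\mathcal A$-span. It is unitriangular, because $\Theta-1$ moves weight from earlier half-edges to later ones. Lusztig's lemma therefore gives unique elements
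$$C_{\mathbf s}=\psi(C_{\mathbf s})\in\mathbf s^*+\sum v\mathbb Z[v]\,\mathbf s'^*.$$
They do not depend on $\boldsymbol\lambda$, and they form the *dual canonical basis*. Let $\{c_{\mathbf s}\}$ be the dual basis of $\mathbf D_{\boldsymbol\lambda}$. Then $c_{\mathbf s}\in\mathbf s+\sum v\mathbb Z[v]\,\mathbf s'$, and $c_{\mathbf s}$ is fixed by the transpose $\psi^t$.

We make duals into modules through $\varphi$, which replaces $\Delta$ by $\Delta'$. Thus the tail of $e$ acts on $\dot{\mathbf U}_{\lambda_e}$ by $a\mapsto\tau_e(u)a$, and the head acts by $a\mapsto a\varphi(u)$. The transpose of $\Theta$ has its first leg in $\mathbf U^+$, which gives the following characterization.

**(HW)** On vectors killed by all $E_i\otimes1$, the map $\beta^t$ equals $\mathrm{flip}\circ\Pi$, and the fused $\psi^t$ equals the unfused one. Such vectors generate under the $\Delta'(F_i)$, which commute with both maps. So these properties determine $\beta^t$ and $\psi^t$.

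### 2.4. Skein algebras

**Proposition 2.2.** *Let $\Gamma$ have one vertex, with all $\tau_e=\tau_0:=-w_0$. Then $\mathbf A_\Gamma^{\mathbf U}$ is the skein algebra of the surface obtained by thickening $\Gamma$. It is spanned by a subset of the dual canonical basis.*

*Proof.* By [BBJ, Co], the skein algebra is the algebra of invariants in the same fusion of copies of $\bigoplus_\mu V(\mu)^*\boxtimes V(\mu)$. There duals are formed with the antipode $S$, and
$$(y\boxtimes x)(y'\boxtimes x')=\beta(y\otimes y')\boxtimes(x\otimes x').$$
We identify this algebra with $\mathcal O$. The operator $T=T''_{w_0,1}$ satisfies
$$TuT^{-1}=S\varphi\tau_0(u),\qquad \Delta(T^{-1})=\Theta(T^{-1}\otimes T^{-1});$$
see [Lu93, 5.3.4] and [BK, §3]. By the first identity, $y\mapsto\tilde y=y\circ T^{-1}$ turns the tail action into the action through $S$. Since $(\varphi\tau_0\otimes\varphi\tau_0)\Theta_{21}=\Theta$, the second identity gives
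$$\langle\beta(\tilde y\otimes\tilde y'),x\otimes x'\rangle=v^{-(\mathrm{wt}\,y,\ \mathrm{wt}\,y')}\langle y\otimes y',\Delta(T^{-1})(x\otimes x')\rangle .$$
This matches the product (2.2).

By (PW) and the tensor product rule, $(\mathbf D_{\boldsymbol\lambda},\{c_{\mathbf s}\})$ is a based module in the sense of [Lu93, 27.1.2], with $v$ inverted. The kernel of the projection to its coinvariants is spanned by basis elements [Lu93, 27.2.5]. Dualizing proves the last assertion. ∎

## 3. Framed Hall modules

In this section we realize $\mathbf D_{\boldsymbol\lambda}$ by functions. We work over the field $\mathbb F_k$ with $4^k$ elements and specialize $v=-2^{-k}$, so that $|\mathbb F_k|=v^{-2}$. Characteristic 2 makes Fourier transforms real.

### 3.1. Induction and restriction

Fix an orientation of $\mathbb I$. For $\mathbb I$-graded spaces $V,W$, put
$$E_{V,W}=\bigoplus_{i\to j}\operatorname{Hom}(V_i,V_j)\oplus\bigoplus_i\operatorname{Hom}(V_i,W_i),\qquad G_V=\prod_i GL(V_i).$$
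The *framing weight* is $\lambda=\sum\dim W_i\,\omega_i$, and the *weight* is $\mu=\lambda-\sum\dim V_i\,\alpha_i$. Set
$$d(\mu)=\dim E_{V,W}-\dim G_V=\tfrac12\big((\lambda,\lambda)-(\mu,\mu)\big).$$
Let $\mathcal H_W$ be the direct sum, over all $\dim V$, of the spaces of real $G_V$-invariant functions on $E_{V,W}$. It carries the form $(f,g)=|G_V|^{-1}\sum_x f(x)g(x)$.

Given $V=V'\oplus V''$ and $W=W'\oplus W''$, let $Y\subset E_{V,W}$ consist of the maps from primed to double-primed summands. Put $\mathsf a=\dim Y$ and $\mathsf b=\dim\operatorname{Hom}_{\mathbb I}(V',V'')$. Define
$$\operatorname{Ind}(f\otimes g)(x)=(f*g)(x)=v^{\mathsf a-\mathsf b}\sum f(\text{quotient})\,g(\text{sub}),$$
$$(\operatorname{Res}f)(x',x'')=v^{\mathsf a+\mathsf b}\sum_{y\in Y}f(x'+x''+y).$$
The first sum runs over the subrepresentations of $x$ with framing $W''$. These maps are adjoint, and are associative and coassociative respectively. For homogeneous $f,g$, put $\chi(f,g)=(\lambda_f,\lambda_g)-(\mu_f,\mu_g)$.

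We need Green's formula [Gr] with no group acting on the framings. Its usual proof (cf. [Lu93, 9.2.4]) applies.

**Lemma 3.1.** *Let $f\in\mathcal H_{W_1}$, $g\in\mathcal H_{W_2}$ and $W_j=W_j'\oplus W_j''$. Writing $\operatorname{Res}f=\sum f'\otimes f''$, and similarly for $g$, we have*
$$\operatorname{Res}(f*g)=\sum v^{\chi(f'',g')}(f'*g')\otimes(f''*g'').$$

*Proof.* At $(x',x'')$, the left side is a sum over $y\in Y$ and over subspaces $V_2\subset V$. Fix $V_2''=V_2\cap V''$ and the image $V_2'$ of $V_2$ in $V'$. There are $|\mathbb F_k|^{\mathsf b(2',1'')}$ such $V_2$. They are permuted transitively by $\operatorname{Hom}_{\mathbb I}(V',V'')\subset G_V$, which preserves $x'+x''+Y$. So we may take $V_2=V_2'\oplus V_2''$.

Then $(V_2,W_2)$ is a subrepresentation exactly when its two parts are subrepresentations of $x'$ and $x''$, and the block $2'\to1''$ of $y$ vanishes. Summing over the blocks $1'\to1''$ and $2'\to2''$ produces $\operatorname{Res}f$ and $\operatorname{Res}g$. The block $1'\to2''$ contributes $|\mathbb F_k|^{\mathsf a(1',2'')}$. Comparing normalizations leaves the exponent $\mathsf a(2',1'')+\mathsf a(1'',2')-2\mathsf b(1'',2')=\chi(f'',g')$. ∎

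By [Ri], $\mathcal H_0$ is the specialization of $\mathbf f$, with $\theta_i$ the constant function $v^{-1}$ in dimension $\alpha_i$. The basis $\mathbf B$ is almost orthonormal, and its dual basis $\{b^*\}$ lies in $\mathbf f_{\mathcal A}$. Define $r_i$ and ${}_ir$ by the components $r_i(f)\otimes\theta_i$ and $\theta_i\otimes{}_ir(f)$ of the restrictions of $f$. For $f,g$ of weights $\mu,\nu$, Lemma 3.1 gives
$$r_i(f*g)=v^{\nu_i}r_if*g+f*r_ig,\qquad {}_ir(f*g)={}_irf*g+v^{\mu_i}f*{}_irg. \tag{3.1}$$

### 3.2. The modules $\mathcal N_W$

Let $\mathcal N_W=\bigcap_i\ker r_i$. It is the orthogonal complement of $\sum_i\mathcal H_W*\theta_i$, and it consists of the $n$ with $\operatorname{Res}_{W,0}n=n\otimes1$. Let $\pi$ be the orthogonal projection onto $\mathcal N_W$. On a tensor product, $\pi$ acts on every factor. Put $\underline{\operatorname{Res}}=\pi\circ\operatorname{Res}$.

By Lemma 3.1, multiplication $\mathcal N_W\otimes\mathcal H_0\to\mathcal H_W$ is an isometry. It is onto by induction on $\dim V$. Hence
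$$f=\sum\pi(f_{(1)})*f_{(2)},\qquad\text{where }\operatorname{Res}_{W,0}f=\sum f_{(1)}\otimes f_{(2)}. \tag{3.2}$$
By (3.1), $\operatorname{Ind}$ preserves the spaces $\mathcal N$. Therefore $\pi(n*f)=n*\pi f$ for $n\in\mathcal N$, and $\operatorname{Res}$ preserves $\ker\pi$. For $n\in\mathcal N_W$ of weight $\mu$, define
$$F_in=\pi(\theta_i*n)=\theta_i*n-v^{\mu_i}n*\theta_i,\qquad E_in=\frac{v^{-\mu_i-1}}{1-v^2}\,{}_ir(n).$$
We write $\dagger$ for adjoints.

**Proposition 3.2.**

1. *These operators make $\mathcal N_W$ a finite-dimensional $\mathbf U$-module, with $F_i^\dagger=v^{-1}K_iE_i$.*
2. *Its highest weights are the dominant $\mu\le\lambda$. The multiplicity of $V(\mu)$ is a monic polynomial in $v^{-2}$ of degree $d(\mu)$.*
3. *$\operatorname{Ind}:\mathcal N_{W'}\otimes\mathcal N_{W''}\to\mathcal N_W$ is an isometric module map for $\Delta'$, with adjoint $\underline{\operatorname{Res}}$.*
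4. *In the setting of Lemma 3.1, the following holds on $\mathcal N_{W_1}\otimes\mathcal N_{W_2}$:*
$$\underline{\operatorname{Res}}\circ\operatorname{Ind}=v^{(\lambda_1'',\lambda_2')}(\operatorname{Ind}\otimes\operatorname{Ind})\circ\beta^t_{23}\circ(\underline{\operatorname{Res}}\otimes\underline{\operatorname{Res}}).$$

*Proof.* (1) The adjoint formula follows from $(\theta_i,\theta_i)=(1-v^2)^{-1}$. By (3.1),
$${}_jr(F_in)=\delta_{ij}(1-v^{2\mu_i})n+v^{-(\alpha_i,\alpha_j)}F_i\,{}_jr(n),$$
which is the relation for $[E_j,F_i]$. Since $\ker\pi$ is stable under left multiplication by $\mathcal H_0$, we have $b^-n=\pi(b*n)$. This gives the Serre relations for the $F_i$, and those for the $E_i$ follow by adjunction. Finiteness is proved next.

(2) The $G_V$-orbits on $E_{V,W}$ are the isomorphism classes of representations of a quiver with one extra vertex of dimension one. Compare the decomposition $\mathcal H_W=\mathcal N_W\otimes\mathcal H_0$ with the Krull–Schmidt theorem. It shows that the dimension of the $\mu$-weight space of $\mathcal N_W$ is the number of indecomposable such representations. These are absolutely indecomposable, since the dimension vector is indivisible.

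By Kac's theorem [Kac, §1.15], this number is either zero or a monic polynomial in $|\mathbb F_k|$ of degree $d(\mu)\ge0$. Thus only finitely many weights occur. Every dominant $\mu\le\lambda$ occurs, since $V(\lambda)\subset\mathcal N_W$. As $d(\mu')<d(\mu)$ for dominant $\mu'>\mu$, descending induction gives the multiplicities.

(3), (4) Equivariance of $\operatorname{Ind}$ follows from (3.1), and that of $\underline{\operatorname{Res}}$ follows by adjunction. For $n\in\mathcal N_W$, coassociativity puts the right leg of $\operatorname{Res}n$ in $\mathcal N$. Adjunction and (3.2) then give
$$\operatorname{Res}_{0,W}n=\sum_{b\in\mathbf B}b\otimes(b^{*-})^\dagger n,\qquad \operatorname{Res}n=\sum_{b\in\mathbf B}(n^{(1)}*b)\otimes(b^{*-})^\dagger n^{(2)}, \tag{3.3}$$
where $\underline{\operatorname{Res}}\,n=\sum n^{(1)}\otimes n^{(2)}$. Insert (3.3) in Lemma 3.1 and apply $\pi$. We obtain the formula in (4), with the scalar times $\beta^t$ replaced by
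$$\gamma(n\otimes n')=\sum_b v^{\chi((b^{*-})^\dagger n,\;n')}\,b^-n'\otimes(b^{*-})^\dagger n .$$
Taking $W_1''=W_2'=0$ gives $\underline{\operatorname{Res}}\circ\operatorname{Ind}=1$, which finishes (3). Taking $W_1'=W_2''=0$ shows that $\gamma$ is a module map. If all $E_in=0$, then $\gamma(n\otimes n')=v^{\chi(n,n')}n'\otimes n$. So (HW) identifies $\gamma$ with $v^{(\lambda_1'',\lambda_2')}\beta^t$. ∎

### 3.3. Kernels

For a diagram automorphism $\tau$, put $W^\tau_i=W_{\tau i}$. Relabel the vertices, then restore the orientation by Fourier transform. This gives an isometry $\tau_*:\mathcal H_W\to\mathcal H_{W^\tau}$ which commutes with induction ([Lu93, 10.2.2], [SV]), and hence with restriction. On $\mathcal N_W$ it satisfies $\tau_*\circ\tau(u)=u\circ\tau_*$.

Let $J$ act by $v^{d(\mu)}$ on weight $\mu$, and let $\{e_j\}$ be an orthonormal weight basis of $\mathcal N_W$. For an edge labelled $\tau$, define
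$$\kappa(a)=\sum_j\tau_*(aJe_j)\otimes e_j\in\mathcal N_{W^\tau}\otimes\mathcal N_W,\qquad a\in\dot{\mathbf U}_\lambda .$$
For a graph $\Gamma$ and weights $\boldsymbol\lambda$, choose $W_e$ of framing weight $\lambda_e$. Put $W_e$ on the head of $e$ and $W_e^{\tau_e}$ on its tail. For a vertex $p$, let $W_p$ be the sum of the spaces on its half-edges. Take the product of the maps $\kappa$, and apply $\operatorname{Ind}$ in order at each vertex. We obtain
$$\kappa_\Gamma:\mathbf D_{\boldsymbol\lambda}\longrightarrow\bigotimes_p\mathcal N_{W_p}.$$

**Proposition 3.3.**

1. *$\kappa_\Gamma$ is equivariant at every vertex.*
2. *The Gram matrix of the $\kappa_\Gamma(c_{\mathbf s})$ tends to the identity as $k\to\infty$.*
3. *If $\Gamma$ is obtained from $\Gamma'$ by fusing two vertices, then $\kappa_\Gamma=\operatorname{Ind}\kappa_{\Gamma'}$ and $\underline{\operatorname{Res}}\,\kappa_\Gamma=\kappa_{\Gamma'}$.*
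4. *Split every $W_e$ according to $\boldsymbol\lambda=\boldsymbol\lambda'+\boldsymbol\lambda''$. Then $\underline{\operatorname{Res}}\,\kappa_\Gamma=v^{N}(\kappa_\Gamma\otimes\kappa_\Gamma)\,m^t$, where $m$ is the product of $\mathbf A_\Gamma$ and $N$ is bilinear in $\boldsymbol\lambda',\boldsymbol\lambda''$.*

*Proof.* Part (3) follows from Proposition 3.2(3). By parts (3) and (4) of that proposition, the remaining assertions reduce to a single edge, and we may take $\tau=1$.

Since $d(\mu+\alpha_i)=d(\mu)-\mu_i-1$, we have $Ju^\dagger J^{-1}=\varphi(u)$. This proves (1).

The pullback of the form along $\kappa$ is contravariant for both actions, and distinct summands $\operatorname{End}V(\mu)$ are orthogonal. The squared norm of $p_\mu$ is $v^{2d(\mu)}$ times the multiplicity of $V(\mu)$, and so tends to 1. Lower crystal bases are orthonormal at $v=0$, so (PW) gives (2).

Finally, $\underline{\operatorname{Res}}\,\kappa(a)$ is the kernel of the operator
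$$\underline{\operatorname{Res}}\circ aJ\circ\operatorname{Ind}=v^{(\lambda',\lambda'')}\Delta'(a)\,\Pi\,(J\otimes J).$$
By (2.1) and (2.2), $\Delta'(a)\Pi=m^t(a)$. This proves (4). ∎

## 4. Canonical bases via perverse sheaves

We now show that $\kappa_\Gamma(c_{\mathbf s})$ is the projection of the trace function of a simple perverse sheaf.

### 4.1. Mixed sheaves

Let $\mathcal X_W=\bigsqcup_V[E_{V,W}/G_V]$, over the field with four elements. For a product $\mathcal X$ of such stacks, let $\mathbf K(\mathcal X)$ be the Grothendieck group of mixed $\overline{\mathbb Q}_\ell$-complexes supported on finitely many components. Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$, and let $v$ act by $[1](\frac12)$. Then $\mathbf K$ is $\mathcal A$-free on the simple perverse sheaves of weight 0. "Pure" will mean pure of weight 0, and $\mathbb D$ denotes Verdier duality. We use the following standard facts.

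* **(a)** The trace functions $t_k$ over the fields $\mathbb F_k$ are jointly injective on $\mathbf K$ [La, 1.1.2]. So the identities of §3 can be used in $\mathbb Q(v)\otimes\mathbf K$.
* **(b)** A pure complex is geometrically semisimple. Its class has coefficients in $\mathbb N[v^{\pm1}]$, which record the graded multiplicities [BBD, §5].
* **(c)** $\operatorname{Ind}$ comes from a normalized smooth pullback and a proper pushforward. It preserves purity and commutes with $\mathbb D$. The map $\tau_*$ comes from the Fourier–Deligne transform, which commutes with $\mathbb D$ in characteristic 2 [La].
* **(d)** $\operatorname{Res}$ comes from hyperbolic localization. Consider complexes weakly equivariant for the scaling of $V''\oplus W''$, which is automatic if $W'$ or $W''$ is zero. On these, $\operatorname{Res}$ preserves purity, and $\mathbb D\operatorname{Res}\mathbb D$ is $v^{-\chi}$ times the opposite restriction [Br].
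* **(e)** $\mathcal X_0$ has finitely many orbits in each dimension, with connected stabilizers. Thus $\mathbf K(\mathcal X\times\mathcal X_0)=\mathbf K(\mathcal X)\otimes\mathbf f_{\mathcal A}$. The basis $\mathbf B$ consists of the IC sheaves of the orbits [Lu90].

**Lemma 4.1.** *Let $x_1,\dots,x_r\in\mathbf K$ be self-dual. Suppose the Hermitian Gram matrix of the $t_k(x_j)$ tends to the identity. Then $x_j=\pm[P_j]$, where the $P_j$ are pure, geometrically simple and pairwise geometrically non-isomorphic perverse sheaves.*

*Proof.* We use the orthogonality theorem [Katz, 1.7.2]. For pure geometrically simple perverse sheaves $P,P'$, the inner product of $t_kP$ and $t_kP'$ is $1+o(1)$ if $P=P'$. It is $o(1)$ if they are not geometrically isomorphic. Every simple perverse sheaf is induced from a geometrically simple one over an extension field [BBD, 5.3.9]. Hence, for pure simple $P,P'$, the Cesàro mean of these inner products is $\delta_{P,P'}$.

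Write $x_j=\sum m_P[P]$ with $m_P\in\mathbb Z$, over simple perverse sheaves of all weights. Let $w$ be the largest weight that occurs. The Cesàro mean of $|\mathbb F_k|^{-w}\|t_kx_j\|^2$ is the sum of the $m_P^2$ in weight $w$. Hence $w=0$ and this sum is 1. Self-duality excludes negative weights, so $x_j=\pm[P_j]$.

If $P_j$ were not geometrically simple, infinitely many $t_kP_j$ would vanish. If two of the $P_j$ were geometrically isomorphic, their inner product would tend to 1 in modulus. ∎

### 4.2. Verdier duality

Formula (3.2) defines $\pi$ on $\mathbf K$ recursively. Its kernel is spanned by the right multiples of nontrivial elements of $\mathbf B$, so it is $\mathbb D$-stable. Thus $\bar n=\pi\mathbb Dn$ is an involution of $\pi\mathbf K$, and it commutes with the $F_i$. We write $\underline b$ for a tuple in $\mathbf B$, with one entry for each factor of $\mathcal X$.

**Lemma 4.2.** *Let $n\in\mathbb Q(v)\otimes\pi\mathbf K$ and $x\in\mathbf K$ be homogeneous. Then*
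$$\mathbb Dn=\sum_{\underline b}\overline{u_{\underline b}\,n}*\underline b,\qquad E_i\pi x=\frac{\pi(\mathbb Dr_i\mathbb Dx-r_ix)}{v^{-1}-v}. \tag{4.1}$$
*Here $u_{\underline b}$ is a tensor product of elements of $\mathbf U^+_{\mathcal A}$ with the same degrees as $\underline b$, and $u_1=1$.*

*Proof.* Apply (3.2) to $\mathbb Dn$, and compute its restriction by (d) and (3.3). Since $b^*\in\mathbf f_{\mathcal A}$, the operator $(b^{*-})^\dagger$ acts on each weight space as an element of $\mathbf U^+_{\mathcal A}$. This gives the first formula.

By (d), $\mathbb Dr_i\mathbb D=v^{-\mu_i-2}\,{}_ir$ on weight $\mu$. So the second formula holds on $\pi\mathbf K$ by the definition of $E_i$. By (3.1), both sides vanish on $\ker\pi$. ∎

**Lemma 4.3.** *For an edge with $\tau=1$, there is a self-dual complex $\mathcal D$ on $\mathcal X_W\times\mathcal X_W$ such that $\kappa(1_\mu)=\pi t_k(\mathcal D)$ for all $k$.*

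*Proof.* Write $G=G_V$ and $E=E_{V,W}$, in weight $\mu$. The kernel of the identity operator on functions is $\delta(x,x')=\#\{g\in G:gx=x'\}$. Thus $\kappa(1_\mu)=v^{d(\mu)}\pi\delta$.

Embed $G$ in $\operatorname{Gr}(V\oplus V)\times\operatorname{Gr}(E\oplus E)$ by sending $g$ to its graphs on $V$ and on $E$. Let $\overline G$ be the closure, and write its points as $z=(\Lambda_z,\mathcal L_z)$. The $\mathcal L_z$ form a vector bundle $\mathcal L$ on $\overline G$, and $\mathcal L\to E\times E$ is proper. Let $\mathcal D$ be the pushforward of the pure IC sheaf of $[\mathcal L/G\times G]$. It is self-dual. Its trace function is $v^{d(\mu)}\delta$ plus a linear combination of the indicator functions of the $\mathcal L_z$ with $z\notin G$. It remains to prove that, for such $z$,
$$\sum_{(x,x')\in\mathcal L_z}n(x)\,n'(x')=0\qquad\text{for all }n,n'\in\mathcal N_W. \tag{4.2}$$

By the Cartan decomposition, over the algebraic closure $z$ is a $G\times G$-translate of $\lim_{t\to0}\eta(t)$ for a nontrivial cocharacter $\eta$. Grade $V$ and $E$ by $\eta$, with $W$ in degree 0. At the limit point,
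$$\mathcal L_z=(E_{>0}\oplus0)+\operatorname{diag}(E_0)+(0\oplus E_{<0}),$$
and $\Lambda_z$ is given by the same formula with $V$ in place of $E$. So one of $\Lambda_z\cap(V\oplus0)$ and $\Lambda_z\cap(0\oplus V)$ is nonzero. By symmetry assume it is the first, and call it $V''$. At the limit point $V''=V_{>0}$. Therefore:

* for every $(x,x')\in\mathcal L_z$, the pair $(V'',0)$ is a subrepresentation of $x$;
* $\mathcal L_z$ contains $Y\oplus0$, where $Y$ consists of the maps along arrows from $V/V''$ to $V''$.

Both statements are invariant under translation, and $V''$ is rational when $z$ is. Now sum over the cosets of $Y\oplus0$ in (4.2). Each coset contributes $n'(x')\sum_{y\in Y}n(x+y)$, which is zero because $\operatorname{Res}_{W,0}n=n\otimes1$. ∎

**Proposition 4.4.** *The map $\kappa_\Gamma$ lifts to an $\mathcal A$-linear map from $\bigoplus\mathcal A\,c_{\mathbf s}$ to $\pi\mathbf K(\prod_p\mathcal X_{W_p})$. It satisfies $\overline{\kappa_\Gamma(a)}=\kappa_\Gamma(\psi^ta)$.*

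*Proof.* The lattice $\dot{\mathbf U}_{\mathcal A}$ is spanned by the bar-invariant elements $b_1^-1_\mu b_2^+$. Their kernels are obtained from $\mathcal D$ by left multiplication by elements of $\mathbf B$ in the two factors, followed by $\tau_*$ and $\pi$. So they are projections of self-dual classes. This proves the proposition for $\Gamma^\circ$.

Suppose it holds for $\Gamma'$, and fuse two vertices to obtain $\Gamma$. Both sides of the required identity commute with the diagonal $F_i$. By (HW), it suffices to consider $n=\kappa_{\Gamma'}(a)$ killed by the $E_i$ of the first of the two vertices. In (4.1), only those $\underline b$ which are trivial at this vertex then occur. Since $\pi(n_1*f)=n_1*\pi f$ for $n_1\in\mathcal N$, we get
$$\pi\,\mathbb D\operatorname{Ind}n=\pi\operatorname{Ind}\mathbb Dn=\operatorname{Ind}\bar n ,$$
as required. ∎

### 4.3. Simple perverse sheaves

Let $\mathbf S_\Gamma\subset\mathbf K$ be the $\mathcal A$-span of the classes $\kappa_\Gamma(c_{\mathbf s})*\underline b$.

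**Theorem 4.5.**

1. *$\mathbf S_\Gamma$ has a basis of pure, self-dual, geometrically simple and geometrically distinct perverse sheaves $P_{\mathbf s,\underline b}$.*
2. *We have $\pi[P_{\mathbf s,1}]=\kappa_\Gamma(c_{\mathbf s})$, and $\pi[P_{\mathbf s,\underline b}]=0$ for $\underline b\ne1$.*
3. *The restrictions in Proposition 3.3(3) and (4) send each $P_{\mathbf s,\underline b}$ to a pure complex. Its class lies in $\mathbf S_{\Gamma'}$, respectively in $\mathbf S_\Gamma\otimes\mathbf S_\Gamma$.*
4. *We have $c_{\mathbf s}\in\mathbf s+\sum v\mathbb N[v]\,\mathbf s'$.*

*Proof.* **Step 1: the basis up to sign.** The Gram matrix of the $\kappa_\Gamma(c_{\mathbf s})*\underline b$ tends to the identity, by Proposition 3.3(2) and the isometry $\mathcal N\otimes\mathcal H_0\cong\mathcal H$. By (4.1) and Proposition 4.4, $\mathbb D$ preserves $\mathbf S_\Gamma$, and it is unitriangular with respect to the degree of $\underline b$. Lusztig's lemma gives self-dual classes
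$$x_{\mathbf s,\underline b}\in\kappa_\Gamma(c_{\mathbf s})*\underline b+\sum_{\deg\underline b'>\deg\underline b}v\mathbb Z[v]\;\kappa_\Gamma(c_{\mathbf s'})*\underline b'. \tag{4.3}$$
Their Gram matrix also tends to the identity. By Lemma 4.1 they equal $\pm[P_{\mathbf s,\underline b}]$. This proves (1), and it proves (2) up to signs $\epsilon_{\mathbf s}$. By uniqueness, disjoint unions of graphs correspond to external products of sheaves.

**Step 2: restriction.** The function $\kappa(a)$ is invariant under the diagonal $GL(W_e)$, which acts on $\mathcal N_{W_e}$ by isometries commuting with $\mathbf U$. It is also invariant under scaling the framing of either half-edge. These invariances pass to all trace functions from $\mathbf S_\Gamma$. By (a), the $P_{\mathbf s,\underline b}$ are weakly equivariant for the corresponding tori. Hence their restrictions are pure by (d).

By Proposition 3.3, formula (3.3) and Lemma 3.1, the classes of these restrictions lie in the rational span of $\mathbf S_{\Gamma'}$, respectively of $\mathbf S_\Gamma\otimes\mathbf S_\Gamma$. These modules are spanned by part of the basis of $\mathbf K$, so (3) follows.

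Put $\mathbf T^+=\sum\mathbb N[v^{\pm1}]\,\epsilon_{\mathbf s}\kappa_\Gamma(c_{\mathbf s})$. By (b), $\pi$ sends into $\mathbf T^+$ every pure complex whose class lies in $\mathbf S_\Gamma$.

**Step 3: the signs for a single edge.** The module $\mathbf S_\Gamma$ is stable under left multiplication by $\mathbf B$ and under the $r_i$. Both operations preserve purity. So the operators $b^-$ preserve $\mathbf T^+$.

Moreover $y=\pi r_i[P_{\mathbf s,1}]$ lies in $\mathbf T^+$, and by (4.3) its coefficients lie in $v\mathbb Z[v]$. By (4.1),
$$E_i\pi[P_{\mathbf s,1}]=(\bar y-y)/(v^{-1}-v).$$
Its coefficients are sums of positive quantum integers, so the $E_i$ preserve $\mathbf T^+$ as well.

The sign of $1_\lambda$ is $+1$, since $\kappa(1_\lambda)$ is the constant function 1 on a point. The element $F_i1_\mu=1_{\mu-\alpha_i}F_i$ is obtained from $1_\mu$ by an $F$ at the tail, and from $1_{\mu-\alpha_i}$ by an $E$ at the head. If it is nonzero in $\dot{\mathbf U}_\lambda$, these two idempotents therefore have the same sign. Such steps connect all the weights of $V(\lambda)$, so every nonzero $1_\mu$ has sign $+1$.

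Each element of $\dot{\mathbf B}$ occurs with coefficient 1 in some $b_1^-1_\mu b_2^+$ [Lu93, 25.2]. The kernel of this product lies in $\mathbf T^+$. So all the signs are $+1$, and the same then holds for $\Gamma^\circ$.

**Step 4: the signs in general.** Split the vertices of $\Gamma$ repeatedly to reach $\Gamma^\circ$. By Step 2, $\underline{\operatorname{Res}}$ maps $\mathbf T^+$ into $\sum\mathbb N[v^{\pm1}]\,\kappa_{\Gamma^\circ}(\mathbf s')$. It sends $\kappa_\Gamma(c_{\mathbf s})$ to $\kappa_{\Gamma^\circ}(c_{\mathbf s})$, in which $\kappa_{\Gamma^\circ}(\mathbf s)$ has coefficient 1. Hence $\epsilon_{\mathbf s}=1$, and (4) follows. ∎

## 5. Monoidal categorification

In this section sheaves are taken over the algebraic closure. For each $\boldsymbol\lambda$ we use the standard coordinate spaces $W_e$, with direct sums given by concatenation.

Let $\mathcal Q_{\boldsymbol\lambda}$ be the category of finite direct sums of shifts of the $P_{\mathbf s,\underline b}$, with graded morphism spaces $\operatorname{Ext}^\bullet$. Define
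$$R_{\boldsymbol\lambda}=\operatorname{Ext}^\bullet\Big(\bigoplus_{\mathbf s}P_{\mathbf s,1},\bigoplus_{\mathbf s}P_{\mathbf s,1}\Big)\Big/\big(\text{maps factoring through sums of }P_{\mathbf s,\underline b},\ \underline b\ne1\big).$$
Let $\mathcal C_{\boldsymbol\lambda}$ be the category of finite-dimensional graded $R_{\boldsymbol\lambda}$-modules. Equivalently, it consists of the graded functors from $\mathcal Q_{\boldsymbol\lambda}$ to finite-dimensional graded vector spaces which vanish on the $P_{\mathbf s,\underline b}$ with $\underline b\neq1$.

The algebra $R_{\boldsymbol\lambda}$ is nonnegatively graded, and its degree-zero part is a product of copies of the ground field indexed by $\mathbf s$. So its simple graded modules are the shifts of one-dimensional modules $L_{\mathbf s}$. Put $\mathcal C_\Gamma=\bigoplus_{\boldsymbol\lambda}\mathcal C_{\boldsymbol\lambda}$.

Let $\operatorname{Res}^\circ$ be the restriction functor without its normalizing shift. By Theorem 4.5(3) and the Künneth formula, it maps $\mathcal Q_{\boldsymbol\lambda'+\boldsymbol\lambda''}$ to $\mathcal Q_{\boldsymbol\lambda'}\otimes\mathcal Q_{\boldsymbol\lambda''}$. Define
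$$(M'\circ M'')(P)=(M'\boxtimes M'')(\operatorname{Res}^\circ P).$$
Let $\xi=\mathsf a+\mathsf b-N$, with $\mathsf a,\mathsf b$ summed over the vertices and $N$ as in Proposition 3.3. It is bilinear in the framing weights and weights of the two factors.

**Theorem 5.1.** *The product $\circ$ is exact in each variable and makes $\mathcal C_\Gamma$ monoidal. Give $\mathcal Z\otimes_{\mathcal A}K_0(\mathcal C_\Gamma)$ the product $v^{\xi}[M'\circ M'']$. Then $[L_{\mathbf s}]\mapsto C_{\mathbf s}$ is an isomorphism onto the $\mathcal Z$-span of the dual canonical basis of $\widehat{\mathbf A}_\Gamma$.*

*Proof.* Restriction preserves $\ker\pi$. So if $\underline b\ne1$, then $\operatorname{Res}^\circ P_{\mathbf s,\underline b}$ has no summand $P_{\mathbf s',1}\boxtimes P_{\mathbf s'',1}$. Hence $M'\circ M''$ belongs to $\mathcal C_\Gamma$. Exactness is checked by evaluating on each $P$.

By base change, every iterate of $\operatorname{Res}^\circ$ is canonically the pullback to block triangular representations, followed by $!$-pushforward to the diagonal blocks. This gives the associativity constraint and the pentagon. The unit is the one-dimensional object of $\mathcal C_0$.

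The graded multiplicity of $L_{\mathbf s}$ in $M$ is the graded dimension of $M(P_{\mathbf s,1})$. For $M=L_{\mathbf s'}\circ L_{\mathbf s''}$, this is the graded multiplicity of $P_{\mathbf s',1}\boxtimes P_{\mathbf s'',1}$ in $\operatorname{Res}^\circ P_{\mathbf s,1}$. By Theorem 4.5(2) and Proposition 3.3(4), it equals $v^{-\xi}$ times the coefficient of $c_{\mathbf s'}\otimes c_{\mathbf s''}$ in $m^t(c_{\mathbf s})$. That coefficient is the coefficient of $C_{\mathbf s}$ in $C_{\mathbf s'}C_{\mathbf s''}$. ∎

**Corollary 5.2.** *In $\mathbf A_\Gamma$ we have*
$$C_{\mathbf s'}C_{\mathbf s''}\in\sum\mathbb N[v^{\pm1/D}]\,C_{\mathbf s},\qquad \mathbf s^*\in C_{\mathbf s}+\sum v\mathbb N[v]\,C_{\mathbf s'}.$$
*The skein algebra of every compact connected oriented surface with nonempty boundary has a basis with structure constants in $\mathbb N[v^{\pm1/D}]$.*

*Proof.* The first formula follows from Theorem 5.1, and the second is the transpose of Theorem 4.5(4). Every such surface other than the disc is the thickening of a one-vertex decorated graph, so Proposition 2.2 applies. The disc is trivial. ∎

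## 6. Dual canonical bases for iquantum groups

We now compare our basis with that of [CLPRW], whose parameter we denote by $\mathsf v=v^{-1}$. Let $\tau$ be a diagram involution.

The algebra $\widehat{\mathbf U}^\imath$, with product $*$, is spanned by the products $\tilde k^\alpha*x$, where $\alpha\in\mathbb N^{\mathbb I}$ and $x\in\mathbf f$. The $\tilde k_i$ commute. By [CLPRW, §§2.4–2.5], the product is determined by
$$\tilde k_j*\vartheta_i=\mathsf v^{(\alpha_j,\,\alpha_{\tau i}-\alpha_i)}\vartheta_i*\tilde k_j,\qquad \vartheta_i*x=\vartheta_ix+(\mathsf v-\mathsf v^{-1})\,\mathsf v^{-(\alpha_{\tau i},\,|x|-\alpha_{\tau i})}\,\tilde k_i*\partial^L_{\tau i}x. \tag{6.1}$$
Here $|x|$ is the degree of $x$. The bar anti-involution fixes $\vartheta_i$ and sends $\tilde k_i$ to $\mathsf v^{(\alpha_i,\alpha_{\tau i})}\tilde k_i$. The standard basis consists of the $\tilde k^\alpha*b^*$, rescaled by powers of $\mathsf v^{1/2}$ so that the bar involution is unitriangular. The dual canonical basis is obtained from it by Lusztig's lemma [CLPRW, §4.3].

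Let $\Gamma$ be one loop labelled $\tau$, with its tail first. Let $\mathcal I\subset\mathbf A_\Gamma$ be the annihilator of $\bigoplus_\zeta\mathbf U^+1_\zeta$.

**Proposition 6.1.** *The space $\mathcal I$ is an ideal spanned by dual canonical basis elements. There is an embedding $\widehat{\mathbf U}^\imath\to\mathbf A_\Gamma/\mathcal I$ which sends standard and dual canonical basis elements to elements of the same kind, up to a power of $v^{1/2}$ depending only on the weight.*

*Proof.* The elements $b^+1_\zeta$ belong to $\dot{\mathbf B}$, so $\mathcal I$ is spanned by standard basis elements. It is an ideal for $\circ$. In (2.3) and in $\psi$, the element $\Theta$ acts through the operators $f\mapsto f(E_{\tau i}\,\cdot\,)$ and $f\mapsto f(\,\cdot\,E_i)$, which preserve $\mathcal I$. So $\mathcal I$ is a $\psi$-stable ideal, and it is spanned by some of the $C_{\mathbf s}$.

In the quotient, let $h_\zeta$ and $g_i$ be dual to $1_\zeta$ and $E_i1_0$. On functionals supported on $\mathbf U^+1_0$, the product $\circ$ is dual to $\Delta'$. The maps $\partial_jf=f(E_j\,\cdot\,)$ therefore satisfy
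$$\partial_j(f\circ f')=\mathsf v^{(\alpha_j,|f'|)}\partial_jf\circ f'+f\circ\partial_jf',\qquad\partial_jg_i=\delta_{ij}.$$
These are the defining rules of $\partial_j^L$. Hence $\vartheta_i\mapsto g_i$ identifies $\mathbf f$ with this space of functionals. It takes $\{b^*\}$ to the basis dual to $\{b^+1_0\}$, since $\mathbf B$ is stable under reversal of words.

For such a functional $f$, formula (2.3) gives
$$h_\zeta\cdot f=v^{-(\zeta,\tau|f|)}h_\zeta\circ f,\qquad g_i\cdot f=g_i\circ f+(v^{-1}-v)\,h_{\alpha_i}\circ\partial_{\tau i}f .$$
It also shows that the $h_\zeta$ commute, and that $h_\zeta\cdot g_i=v^{(\zeta,\alpha_i-\alpha_{\tau i})}g_i\cdot h_\zeta$. These are the relations (6.1), with $\tilde k_i\mapsto h_{\alpha_i}$. The resulting homomorphism sends the standard basis, up to powers of $v^{1/2}$, bijectively onto the functionals dual to $b^+1_\zeta$ with $\zeta\in\mathbb N^{\mathbb I}$.

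On weight $\mu$, set $\psi^\natural=v^{\operatorname{ht}\mu-(\mu,\mu)/2}\psi$. By Lemma 2.1 this is an anti-involution. It fixes $g_i$ and sends $h_{\alpha_i}$ to $\mathsf v^{(\alpha_i,\alpha_{\tau i})}h_{\alpha_i}$. So it extends the bar involution of $\widehat{\mathbf U}^\imath$.

Unitriangularity now forces the power of $v$ relating the two standard bases to be $\frac12(\operatorname{ht}\mu-(\mu,\mu)/2)$. The statement about dual canonical bases follows from the uniqueness in Lusztig's lemma. ∎

**Theorem 6.2.** *Let $\widehat{\mathbf U}^\imath$ be quasi-split of simply-laced finite type. There is a monoidal abelian category of finite length, with exact product, whose Grothendieck ring twisted by a bicharacter is the integral form of $\widehat{\mathbf U}^\imath$ over $\mathcal Z$. Its simple objects give the dual canonical basis up to powers of $v$.*

*Moreover, the structure constants of this basis lie in $\mathbb N[\mathsf v^{\pm1/2}]$, and the standard basis expands in it with off-diagonal coefficients in $\mathsf v^{-1}\mathbb N[\mathsf v^{-1}]$.*

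*Proof.* Choose $\lambda$ such that the image of $\mathbf A_\lambda$ in $\mathbf A_\Gamma/\mathcal I$ contains $1$, the $g_i$ and the $h_{\alpha_i}$. Grade $\widehat{\mathbf U}^\imath$ by $\deg\vartheta_i=1$ and $\deg\tilde k_i=2$. Its degree $r$ part then lies in the image of $\mathbf A_{r\lambda}$.

In $\mathcal C_{r\lambda}$, take the Serre subcategory generated by those $L_{\mathbf s}$ for which $C_{\mathbf s}$ lies in $\mathcal I$ or maps into that degree $r$ part. By Proposition 6.1 and Theorem 5.1, the sum of these categories over $r$ is monoidal. The $L_{\mathbf s}$ with $C_{\mathbf s}\in\mathcal I$ generate a Serre tensor ideal in it. Since the product is exact, it descends to the Serre quotient, which is the required category. The positivity statements follow from Corollary 5.2. ∎

Taking $\mathbb I\sqcup\mathbb I$, with $\tau$ exchanging the two copies, gives the Drinfeld double $\widehat{\mathbf U}$.

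**Remark 6.3.** The positivity of the transition matrix is conjectured in [CLPRW, §4.3] for all finite types. There is an obstruction outside the simply-laced case.

In the Drinfeld double, take a dual canonical element $b$ of one half and the generator $\vartheta_i$ of the other. Let $S$ be the corresponding standard element. The recursion of [CLPRW, §2.5] expresses $\vartheta_i*b-S$ and $b*\vartheta_i-S$ through the skew derivatives of $b$, and the bar involution exchanges the two products. Each off-diagonal coefficient $p$ of $S$ therefore satisfies $\bar p-p=(\mathsf v_i-\mathsf v_i^{-1})m$. Here $m$ runs, up to powers of $\mathsf v$, over the structure constants for multiplication by $\theta_i$ in $\mathbf B$.

If $p\in\mathsf v^{-1}\mathbb N[\mathsf v^{-1}]$, then $m(1)\geq0$. Tsuchioka [Ts] reports a computation in type $G_2$ with $m=-1$. We have not rechecked it; granting it, the conjecture fails in that type.
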